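# Diamond can fail at an inaccessible cardinal under GCH

Claude

*Autonomous unpublished manuscript*

**Abstract.** From an inaccessible limit of supercompact cardinals we obtain a model of GCH with an inaccessible cardinal κ at which both $\diamondsuit_\kappa$ and the weak diamond $\Phi_\kappa$ fail.

## 1. Introduction

Let κ be regular and uncountable. The principle $\diamondsuit_\kappa$ asserts that there is $\langle D_\gamma:\gamma<\kappa\rangle$ such that every $f:\kappa\to2$ satisfies $f\restriction\gamma=D_\gamma$ stationarily often. The weaker principle $\Phi_\kappa$ asserts that for every $\chi:2^{<\kappa}\to2$ there is $g:\kappa\to2$ such that every $f$ satisfies $\chi(f\restriction\gamma)=g(\gamma)$ stationarily often. By the usual coding, $f$ may be allowed to take values in any fixed set of size κ.

**Previous results.** GCH implies $\Phi_\kappa$ at every successor cardinal [5], and $\diamondsuit_\kappa$ at every successor cardinal above $\omega_1$ (Gregory and Shelah; see [14]). Shelah [14] asked what can be proved at inaccessible cardinals.

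Woodin used Radin forcing to make $\diamondsuit_\kappa$ fail at an inaccessible, and even at a Mahlo cardinal. This was extended to weak diamond by Ben-Neria, Garti and Hayut [2], to the least inaccessible by Golshani [11], and to cardinals with stronger reflection properties in [1, 3]. Ben-Neria and Zhang [4] found a second method, based on Gitik's overlapping extenders. In all these models GCH fails unboundedly often below κ.

Under GCH, only failures of $\diamondsuit(S)$ on particular stationary sets $S\subseteq\kappa$ were known (Shelah, Gitik; see [4], and compare [6]). Cummings and Magidor showed that $\diamondsuit_\kappa$ holds in every Radin extension at κ of a GCH model in which κ stays regular (see [4]). The introduction of [4] singles out two main problems: whether diamond can fail at a weakly compact cardinal, and whether it can fail at an inaccessible under GCH. We solve the second, and the solution covers weak diamond too.

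**Theorem.** *Assume GCH. Let κ be an inaccessible limit of $\kappa^+$-supercompact cardinals. Then there is a set-generic extension $W$ in which GCH holds, κ is inaccessible, and both $\diamondsuit_\kappa$ and $\Phi_\kappa$ fail.*

GCH can be forced while preserving supercompact cardinals [13], so an inaccessible limit of supercompacts suffices for consistency. We do not claim that this is optimal, and we do not treat Mahlo or weakly compact κ.

**Method.** We use the idea of Gitik and Jirattikansakul [8, 9] for Magidor-type forcing with no measure on the top cardinal. The Cohen-like part of a condition consists of *names over the lower parts*, which keeps the upper part closed. Regularity of κ is secured by attaching in advance, to each possible lower part, the information that answers the next question.

We apply this to a length-κ version of diagonal supercompact Magidor forcing [10, 15]. As in [4], its embeddings reach beyond κ, and this defeats guessing. Its collapses give GCH, but it singularizes κ. We therefore pass to an inner model that sees the generic only through a generic array of names. The array is built by a fusion argument in the style of [7].

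**Conventions.** Stronger conditions are smaller. Juxtaposition denotes composition of partial functions. The sets $V_\alpha$ and $H(\theta)$ are computed in the ground model $V$.

## 2. A diagonal Magidor forcing

Fix an increasing sequence $\langle\kappa_i:i<\kappa\rangle$ of $\kappa^+$-supercompact cardinals below κ such that
$$\mu_i:=\sup(\{\omega\}\cup\{\kappa_j:j<i\})<\kappa_i .$$
Note that $i\le\mu_i$.

### Measures

We define systems and objects by recursion. For $\gamma\le\kappa$, a *γ-system* is a pair $v=(\lambda_v,\langle U^v_i:i<\gamma\rangle)$. Here $\lambda_v$ is inaccessible, with $\mu_\gamma<\lambda_v<\kappa_\gamma$ if $\gamma<\kappa$, and $\lambda_v=\kappa$ if $\gamma=\kappa$.

An *object of level $i$ over λ* is a pair $y=(v_y,\sigma_y)$, where $v_y$ is an $i$-system and $\sigma_y$ is an injection of $\lambda_y:=\lambda_{v_y}$ into λ. For an injection ρ defined on $\operatorname{ran}\sigma_y$, put $\rho y=(v_y,\rho\sigma_y)$.

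Each $U_i^v$ must be a $\kappa_i$-complete ultrafilter on the objects of level $i$ over $\lambda_v$, with three properties.

* *Fineness:* each $\alpha<\lambda_v$ lies in $\operatorname{ran}\sigma_y$ for almost all $y$.
* *Normality:* if $f(y)\in\operatorname{ran}\sigma_y$ for almost all $y$, then $f$ is almost everywhere constant.
* *Coherence:* if $j<i$ and $X\in U^v_j$, then $\{z:\sigma_yz\in X\}\in U_j^{v_y}$ for almost all $y$.

For $i<\kappa$, every $i$-system belongs to $V_{\kappa_i}$.

We construct a κ-system. Given $\langle U_j:j<i\rangle$, take a $\kappa^+$-supercompactness embedding $\pi:V\to M$ with critical point $\kappa_i$. By GCH, $u=(\kappa,\langle U_j:j<i\rangle)$ belongs to $M$. There it is an $i$-system with respect to $\pi(\langle\kappa_j:j\le i\rangle)$. Put
$$X\in U_i\iff (u,\pi\restriction\kappa)\in\pi(X).$$
Completeness, fineness and normality are immediate. Coherence holds because $(\pi\restriction\kappa)z=\pi(z)$ for objects $z$ of level below $i$.

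Fix this system. Writing $\ulcorner\cdot,\cdot\urcorner$ for Gödel pairing, $U_i$-almost all $y$ also satisfy
$$\sigma_y(\ulcorner i,\beta\urcorner)=\ulcorner i,\sigma_y(\beta)\urcorner\quad\text{for all }\beta<\lambda_y. \tag{1}$$

From now on objects are over κ unless stated otherwise. Write $z\prec y$ if $z$ has lower level than $y$ and $\operatorname{ran}\sigma_z\subseteq\operatorname{ran}\sigma_y$. For $i$ below the level of $y$, let $U_i^y$ be the image of $U_i^{v_y}$ under $z\mapsto\sigma_yz$. It is an ultrafilter on all objects of level $i$, concentrating on those $\prec y$.

The following facts hold for the measures $U_i^y$, and equally for the measures $U_i$.

**(C)** For $j<i$, we have $X\in U_j^y$ iff $X\in U_j^z$ for $U_i^y$-almost all $z$.

**(N)** Let $|Y|<\kappa_i$ and $\nu<\kappa_i$. If $f(z)$ is a ν-sequence from $Y\cup\operatorname{ran}\sigma_z$ for $U_i^y$-almost all $z$, then $f$ is almost everywhere constant. Hence the same holds if $f(z)$ is an object $\prec z$, or a finite set of such objects.

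### Conditions

A *stem* is a finite partial function $s$ on κ that is $\prec$-increasing, with $s(i)$ of level $i$. Its *top level* is $\max\operatorname{dom}s$, and its *top object* is its value there. At most $\lambda_y$ stems have top object $y$.

For $i\notin\operatorname{dom}s$, let $U_i^s=U_i^{s(k)}$, where $k$ is the next level of $s$ above $i$. If there is no such level, let $U_i^s=U_i$. For $U_i^s$-almost all $y$, the function $s+y=s\cup\{(i,y)\}$ is a stem.

A condition of $\mathbb M$ is a function $m$ on κ, with a stem $s=s^m$, such that $m(i)=\{s(i)\}$ for $i\in\operatorname{dom}s$ and $m(i)\in U_i^s$ otherwise. The order is coordinatewise inclusion. Conditions with the same stem are compatible.

Call $m$ *pruned* if, for all $i\notin\operatorname{dom}s$ and $y\in m(i)$, the function $s+y$ is a stem and $m(j)\in U_j^{s+y}$ for all $j\notin\operatorname{dom}(s+y)$. Using (C) and shrinking $m(i)$ by recursion on $i$, we can prune any condition without changing its stem.

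Suppose $m$ is pruned and $t\supseteq s^m$ is a stem with $t(i)\in m(i)$ for all $i\in\operatorname{dom}t$. Replacing these $m(i)$ by $\{t(i)\}$ gives a condition $m+t\le m$.

**Lemma 1 (integration).** *Let $s$ be a stem and $i\notin\operatorname{dom}s$. Suppose $m_y$ is a condition with stem $s+y$ for each $y$ in a set $Y\in U_i^s$. Then there is $m$ with stem $s$ such that every extension of $m$ is compatible with some $m_y$.*

*Proof.* Let $j\notin\operatorname{dom}s$. If $j>i$, put
$$m(j)=\{z:z\in m_y(j)\text{ for all }y\in Y\text{ with }y\prec z\}.$$
This set lies in $U_j^s$ by (N).

If $j<i$, put $m(j)=\{z:z\in m_y(j)\text{ for almost all }y\}$. By (N), for almost all $y$ the sets $m(j)$ and $m_y(j)$ agree on objects $\prec y$. Thus $m(j)\in U_j^{s+y}$ for almost all $y$. So $m(j)\in U_j^s$, either trivially or by (C). Let $m(i)$ be the set of $y\in Y$ for which this agreement holds at all such $j<i$.

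Given $n\le m$, extend it so that its stem has an object $y$ at level $i$. Shrink its sets to objects $\prec y$ below level $i$, and to objects $\succ y$ above it. The result extends $m_y$. ∎

**Lemma 2 (avoidance).** *Let $S$ be a set of stems and let $s_0\notin S$ be a stem. Suppose that whenever $s\supseteq s_0$ is a stem outside $S$, and $i\notin\operatorname{dom}s$ lies above $\operatorname{dom}s\setminus\operatorname{dom}s_0$, we have $s+y\notin S$ for $U_i^s$-almost all $y$. Then some condition with stem $s_0$ has no extension with stem in $S$.*

*Proof.* For such $s$ and $i$ we have $U_i^s=U_i^{s_0}$. Let $m(i)$ be the set of $y$ such that $s+y\notin S$ for every such $s$. By (N), $m(i)\in U_i^{s_0}$. Given an extension of $m$, add its new objects to $s_0$ in increasing order of level. No step enters $S$. ∎

An $\mathbb M$-generic $G$ gives a $\prec$-increasing sequence $x=\langle x_i:i<\kappa\rangle$. Write $x_i=(v_i,\sigma_i)$ and $\lambda_i=\lambda_{v_i}$. The phrase *for large $F\subseteq\gamma+1$* means: for all finite $F\subseteq\gamma+1$ containing some fixed finite set, which includes γ.

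**(G1)** For limit $\gamma<\kappa$, $\operatorname{ran}\sigma_\gamma=\bigcup_{j<\gamma}\operatorname{ran}\sigma_j$.

**(G2)** If $\langle Y_i:i<\kappa\rangle\in V$ and $Y_i\in U_i$ for all $i$, then $x_i\in Y_i$ for all sufficiently large $i$.

**(G3)** Suppose an absolute statement about $x\restriction(\gamma+1)$, with parameters in $V$, is true. Then for large $F\subseteq\gamma+1$ it is forced by a condition with stem $x\restriction F$.

The first two follow from fineness and density. For (G3), the conditions with $m(\gamma)=\{x_\gamma\}$ form the product of their lower and upper parts. So the statement is forced by the lower part of a pruned $m\in G$, and hence by the lower part of $m+x\restriction F$ for large $F$.

## 3. The array of names and the model $W$

A *column* is an ordinal $\xi<\kappa^+$. It is *short* if $\xi<\kappa$ and *long* otherwise. Its *rows* are the ordinals $j<\min(\xi,\kappa)$. An *instruction* for ξ assigns to each row $j$ an entry of one of two kinds.

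* A *live* entry is $(\infty,c)$. For short ξ, $c$ is a partial function $\kappa\to\kappa$ that agrees with the identity outside a set of size at most $\mu_\xi$. For long ξ, $c$ is a function $\kappa\to2$.
* A *frozen* entry is $(k,c)$, where $j\le k<\min(\xi,\kappa)$. Here $c$ is a partial function from $\kappa_k$ to κ if ξ is short, and from $\kappa_k$ to $2$ if ξ is long.

If ξ is a short limit ordinal, we require that all sufficiently high rows have the entry $(\infty,\mathrm{id})$.

An assignment of instructions to an initial segment of the columns is *evaluated along $x$* by recursion on columns. Put $Z(j,j)=\mathrm{id}_{\lambda_j}$. If row $j$ of column ξ has entry $(k,c)$, put
$$Z(j,\xi)=\begin{cases}\sigma_\xi^{-1}\,c\,\sigma_j&\text{if }k=\infty,\\ \sigma_\xi^{-1}\,c\,Z(j,k)&\text{otherwise,}\end{cases}$$
omitting $\sigma_\xi^{-1}$ when ξ is long. So a frozen entry accesses row $j$ only through a value already computed.

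Let $a$ assign instructions to some set of columns. An ordinal $\gamma<\kappa$ is a *cut* of $a$ if no short column $\xi>\gamma$ of $a$ has a live entry in a row $\le\gamma$. The forcing $\mathbb A$ consists of those $a$ such that:

1. $|\operatorname{dom}a|\le\kappa$;
2. the cuts of $a$ contain a club of κ;
3. for each $j<\kappa$, fewer than κ long columns of $a$ have a live entry in row $j$.

It is ordered by reverse inclusion. Write $a'\le_\gamma a$ if $a'\le a$, every new column is above γ, and no new column has a live entry in a row $\le\gamma$. Both orders are closed under unions of decreasing sequences of length less than κ. Let $a_{>\gamma}$ be the restriction of $a$ to the columns above γ.

Force with $\mathbb A\times\mathbb M$, which has size $\kappa^+$. We obtain an assignment $A$ of instructions to all columns, together with a sequence $x$. Let $Z$ consist of $\langle v_j:j<\kappa\rangle$ and the evaluation of $A$ along $x$. We regard $Z$ as a set of ordinals, by a coding fixed in $V$. Our model is
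$$W=V[Z].$$
It is a generic extension of $V$ by a complete subalgebra of the completion of $\mathbb A\times\mathbb M$ [12, Chapter 15]. Each of its elements lies in $L[t,Z]$ for some set of ordinals $t\in V$.

### Blocks, traces and walks

A *γ-block* is an assignment, in $V$, of instructions to all columns $\le\gamma$. For inaccessible $\lambda>\mu_\gamma$, a *γ-block over λ* is defined in the same way with λ in place of κ. There are at most $\lambda^{\mu_\gamma}=\lambda$ of these.

Let $y$ have level γ. The *trace* of a γ-block on $y$ is the block over $\lambda_y$ obtained by replacing each live $c$ by $\sigma_y^{-1}c\sigma_y$ and each frozen $c$ by $\sigma_y^{-1}c$.

Conversely, a block over $\lambda_y$ has a *lift* by $y$. Replace each frozen $c$ by $\sigma_yc$. Replace each live $c$ by $\sigma_yc\sigma_y^{-1}$, extended by the identity outside $\operatorname{ran}\sigma_y$. The trace of the lift is the original block.

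Induction on columns gives the following.

**(T)** The evaluation of a γ-block along $x$ equals the evaluation of its trace on $x_\gamma$ along $\langle\sigma_\gamma^{-1}x_j:j\le\gamma\rangle$. The same holds for any $\prec$-increasing sequence in place of $x$.

A *walk* for a γ-block is a finite $K\subseteq\gamma+1$, containing γ, such that for each $j\in\gamma\setminus K$ the entry in row $j$ of column $\min(K\setminus j)$ is $(\infty,\mathrm{id})$. Any two γ-blocks have a common walk. To find one, descend from γ, passing from $k>0$ to some $k'<k$ such that column $k$ of both blocks has the entry $(\infty,\mathrm{id})$ in all rows of $(k',k)$. For a walk $K$, the evaluation satisfies
$$\sigma_j=\sigma_k\,Z(j,k)\qquad\text{for }j\le\gamma\text{ and }k=\min(K\setminus j).\tag{2}$$

We record three properties of $W$.

**(W1)** For limit $\gamma<\kappa$, $Z(j,\gamma)=\sigma_\gamma^{-1}\sigma_j$ for all sufficiently large $j<\gamma$. By (G1), the ranges of these maps increase to $\lambda_\gamma$. In particular $|\lambda_\gamma|^W\le\mu_\gamma$.

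**(W2)** $x\restriction(\gamma+1)\in W$ for each $\gamma<\kappa$. This follows from (2), since the finitely many $\sigma_k$ with $k\in K$ belong to $V$.

**(W3)** For each $c:\kappa\to2$ in $V$, the sequence $\langle c\sigma_j:j<\kappa\rangle$ lies in $W$. Indeed, by density some long column has the entry $(\infty,c)$ in every row.

## 4. Symmetry

A statement is *invariant* if it has the form "$V[\dot Z]\models\varphi(\dot Z,t)$" with $t\in V$. A *term* is a name for an element of $V[\dot Z]$ defined there from $\dot Z$ and a parameter in $V$. Every element of $W$ is the value of a term.

Write $(a,s)\Vdash^*\varphi$ if $(a,m)\Vdash\varphi$ for some $m$ with stem $s$. No pair $*$-forces two contradictory statements. Pruning and Lemma 1 give, for $i\notin\operatorname{dom}s$,
$$(a,s)\Vdash^*\varphi\iff(a,s+y)\Vdash^*\varphi\text{ for }U_i^s\text{-almost all }y.\tag{3}$$
Write $(a,s)\equiv(a',s')$ if the two pairs $*$-force the same invariant statements.

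Two stems $s,s'$ with top level γ are *similar* if they have the same domain and the same system at each level. If $x$ extends $s$, its *transfer* to $s'$ is $x'=\langle(v_j,\sigma'_j):j\le\gamma\rangle$, where
$$\sigma_j'=\sigma_{s'(k)}\,\sigma_{s(k)}^{-1}\,\sigma_j,\qquad k=\min(\operatorname{dom}s\setminus j).$$

**Lemma 3 (symmetry).** *Let $a\in\mathbb A$ have no columns $\le\gamma$. Let $b,b'$ be γ-blocks, and let $s,s'$ be similar stems with top level γ. Suppose some condition with stem $s$ forces the following about $x$ and its transfer $x'$:*

1. *$b$ along $x$ and $b'$ along $x'$ have the same evaluation;*
2. *$c\sigma_j=c\sigma'_j$ whenever $(\infty,c)$ is an entry of $a$ in a row $j\le\gamma$.*

*Then $(a\cup b,s)\equiv(a\cup b',s')$.*

*Proof.* For $k\in\operatorname{dom}s$, choose a permutation $\rho_k$ of κ that moves fewer than $\kappa_\gamma$ points and satisfies $\rho_ks(k)=s'(k)$. Put $\rho_j=\rho_{\min(\operatorname{dom}s\setminus j)}$ for $j\le\gamma$, and $\rho_j=\mathrm{id}$ for $j>\gamma$. For $j\notin\operatorname{dom}s$, the map $\rho_j$ carries $U_j^s$ to $U_j^{s'}$.

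Take $m$ with stem $s$ that forces clauses 1 and 2. Shrink it so that $s+z$ and $s'+\rho_jz$ are stems whenever $j\notin\operatorname{dom}s$ and $z\in m(j)$. For $n\le m$ put $(\rho n)(j)=\rho_j[n(j)]$.

We check that $\rho n$ is a condition. If $j<k$ are consecutive levels of $s^n$, then either $\rho_j=\rho_k$ or $j\in\operatorname{dom}s$. In both cases the image objects are $\prec$-increasing. If $j\notin\operatorname{dom}s^n$, then $\rho_j=\rho_k$ for the next level $k$ of $s^n$, or $\rho_j=\mathrm{id}$ if there is none. So the image sets have measure one. The same argument applies to the inverse maps. Hence $n\mapsto\rho n$ is an isomorphism between the cones below $m$ and $\rho m$.

Send an extension $a\cup b\cup d$ of $a\cup b$, with $d$ consisting of the new columns, to $a\cup b'\cup d'$. Here $d'$ replaces each live entry $(\infty,c)$ in a row $j\le\gamma$ by $(\infty,c\rho_j^{-1})$. These entries are legal, since $\kappa_\gamma\le\mu_\xi$ for short $\xi>\gamma$. The positions of live entries above column γ do not change. So this is an isomorphism between the cones below $a\cup b$ and $a\cup b'$.

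The product of the two isomorphisms leaves $Z$ unchanged. For columns $\le\gamma$ this is clause 1. For live entries in rows $j\le\gamma$ of later columns, use clause 2 for the columns of $a$, and $c\rho_j^{-1}\rho_j\sigma_j=c\sigma_j$ for the others. All remaining values agree by induction on columns.

Thus $(a\cup b,n)$ and $(a\cup b',\rho n)$ force the same invariant statements, for every $n\le m$. Witnesses to $\Vdash^*$ can be taken below $m$ and $\rho m$ respectively, so the lemma follows. ∎

Let $a$ have no columns $\le\gamma$, let $b$ be a γ-block, and let $s$ have top object $y$ of level γ. The *$a$-type* of $(b,s)$ consists of:

* the collapsed stem $\sigma_y^{-1}s$, which includes $v_y$;
* the trace of $b$ on $y$;
* the functions $c\sigma_y$, indexed by the live entries $(\infty,c)$ of $a$ in rows $\le\gamma$.

**Corollary 4.** *If $(b,s)$ and $(b',s')$ have the same $a$-type, then $(a\cup b,s)\equiv(a\cup b',s')$. In particular this holds if $s=s'$ and the two blocks have the same trace on its top object.*

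*Proof.* Let $y,y'$ be the top objects. The transfer satisfies $\sigma_{y'}^{-1}\sigma'_j=\sigma_y^{-1}\sigma_j$. So clause 1 of Lemma 3 follows from (T), and clause 2 follows from $c\sigma_y=c\sigma_{y'}$. ∎

**Lemma 5 (freezing).** *Let $a'\le a$ and suppose $b=a'\restriction(\gamma+1)$ is a γ-block. Let $s$ have top level γ, and suppose $\operatorname{dom}s$ contains a walk $K$ for $b$. Then there is $a''\le_\gamma a$ with $(a''\cup b,s)\equiv(a',s)$.*

*Proof.* Consider the columns of $a'\setminus a$ above γ. Replace each live entry $(\infty,c)$ in a row $j\le\gamma$ by the frozen entry $(k,c\sigma_{s(k)})$, where $k=\min(K\setminus j)$. Add the resulting columns to $a$, obtaining $a''$.

The conditions $a'$ and $a''\cup b$ have the same domain, so substituting one for the other is an isomorphism of their cones. By (2), the substitution leaves $Z$ unchanged whenever $x$ extends $s$. ∎

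## 5. Fusion and the Prikry property

Let $T$ be a term for an ordinal. Say that $(a,s)$ *bounds* $T$ if $(a,s)\Vdash^*T<\delta$ for some $\delta<\kappa$. We identify an invariant statement φ with the term whose value is $0$ if φ holds and κ otherwise. Bounding this term means $*$-forcing φ.

**Lemma 6.** *Let γ be a cut of $a\in\mathbb A$, and let $\mathcal T$ be a set of fewer than κ ordinal terms. There are $a^+\le_\gamma a$ and $\delta<\kappa$ with the following property. Suppose $a'\le a^+$, $b=a'\restriction(\gamma+1)$ is a γ-block, $\operatorname{dom}s\subseteq\gamma+1$, and $(a',s)$ bounds $T\in\mathcal T$. Then $(a^+\cup b,s)\Vdash^*T<\delta$.*

*Proof.* Since γ is a cut, $a_{>\gamma}$ has fewer than κ live entries in rows $\le\gamma$. As κ is inaccessible, there are fewer than κ many $a_{>\gamma}$-types. A $\le_\gamma$-extension adds no such entries, so it does not change types.

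Choose a representative of each type realized by a pair $(b,s)$ with $b\supseteq a\restriction(\gamma+1)$. List all triples $(b,s,T)$ with $(b,s)$ a representative and $T\in\mathcal T$. Build a $\le_\gamma$-decreasing sequence from $a$, taking unions at limits. At the step for $(b,s,T)$, pass if possible to a $\le_\gamma$-extension $a''$ such that $(a''\cup b,s)$ bounds $T$. Let $a^+$ be the union, and let δ exceed all the bounds obtained.

Let $a',b,s,T$ be as in the statement, and fix a walk $K$ for $b$. First suppose $K\subseteq\operatorname{dom}s$. By Lemma 5, there is $a''\le_\gamma a^+$ such that $(a''\cup b,s)$ bounds $T$. By Corollary 4, the same holds with the representative $(b_0,s_0)$ in place of $(b,s)$. So the step for $(b_0,s_0,T)$ succeeded, and $(a^+\cup b_0,s_0)\Vdash^*T<\delta$. Corollary 4 transfers this back to $(b,s)$.

The general case follows by induction on $|K\setminus\operatorname{dom}s|$, using both directions of (3). ∎

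**Lemma 7 (reduction).** *Let $\langle\mathcal T_i:i<\kappa\rangle$ be a $\subseteq$-increasing sequence of sets of ordinal terms, each of size less than κ. For densely many $a^*\in\mathbb A$ there is $h:\kappa\to\kappa$ with the following property. Suppose $s$ has top level $i$, $a'\le a^*$, $i+1\subseteq\operatorname{dom}a'$, and $(a',s)$ bounds $T\in\mathcal T_i$. Then*
$$(a^*\cup a'\restriction(i+1),\,s)\Vdash^*T<h(i).$$

We say that such an $a^*$ *reduces* the sequence.

*Proof.* Starting from any $a_0$, construct conditions $a_\zeta$, decreasing clubs $C_\zeta$ of cuts of $a_\zeta$, and a continuous increasing sequence of ordinals $\gamma_\zeta\in C_\zeta$, for $\zeta<\kappa$. Obtain $a_{\zeta+1}\le_{\gamma_\zeta}a_\zeta$ and $\delta_\zeta$ by applying Lemma 6 to $\mathcal T_{\gamma_\zeta}$. At limits take the union of the conditions, the intersection of the clubs, and the supremum of the ordinals.

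Every point of the club $E=\{\gamma_\zeta:\zeta<\kappa\}$ is a cut of $\bigcup_\zeta a_\zeta$. No live entry is added to row $j$ once $\gamma_\zeta\ge j$. So this union is a condition.

Extend it to $a^*$ by filling in each missing short column ξ that is not a limit point of $E$. Use the entry $(j,\varnothing)$ in rows $j\le\sup(E\cap\xi)$, and $(\infty,\mathrm{id})$ in the other rows. The points of $E$ remain cuts.

Given $i$, let $\gamma_\zeta=\min(E\setminus i)$ and put $h(i)=\delta_\zeta$. All columns in $(i,\gamma_\zeta]$ belong to $\operatorname{dom}a^*$. So for $a'$ as in the statement, $a'\restriction(\gamma_\zeta+1)$ is a block contained in $a^*\cup a'\restriction(i+1)$. The conclusion follows from the choice of $a_{\zeta+1}$. ∎

**Lemma 8.** *Let $a^*$ reduce $\langle\mathcal T_i\rangle$. Let $i$ lie above the levels of a stem $s$, and let $T\in\mathcal T_i$. Suppose that for $U_i$-almost all $y$ we have $a_y\le a^*$ such that $i+1\subseteq\operatorname{dom}a_y$ and $(a_y,s+y)$ bounds $T$.*

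*Then there is an $i$-block $b\supseteq a^*\restriction(i+1)$ such that $(a^*\cup b,s)$ bounds $T$. Moreover, for almost all $y$, the blocks $b$ and $a_y\restriction(i+1)$ have the same trace on $y$.*

*Proof.* In $a_y\restriction(i+1)$, replace each instruction outside $a^*$ by the lift of its trace on $y$. Call the result $b_y$. The trace has not changed, so Lemma 7 and Corollary 4 give
$$(a^*\cup b_y,s+y)\Vdash^*T<h(i).$$
There are at most $\mu_i$ replaced entries. Each is specified by its kind and at most $\mu_i$ ordinals from $\mu_i\cup\operatorname{ran}\sigma_y$. By (N), $b_y$ equals a fixed $b$ for almost all $y$. Now apply (3). ∎

**Lemma 9 (Prikry property).** *For every $a\in\mathbb A$, nonempty stem $s_0$ and ordinal term $T$, there is $a'\le a$ such that $(a',s_0)$ either bounds $T$ or $*$-forces $T\ge\kappa$. In particular, invariant statements can be decided without changing the stem.*

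*Proof.* Let $i_0$ be the top level of $s_0$. Take $a^*\le a$ that reduces the constant sequence $\{T\}$ and has $i_0+1\subseteq\operatorname{dom}a^*$. Let $S$ be the set of stems $s$ such that $(a',s)$ bounds $T$ for some $a'\le a^*$. If $s_0\in S$ we are done, so assume not.

We verify the hypothesis of Lemma 2. Let $s$ and $i$ be as there, and suppose $s+y\in S$ for almost all $y$. If $i>i_0$, Lemma 8 gives $s\in S$. If $i<i_0$, then $s+y$ has top level $i_0$, so $(a^*,s+y)\Vdash^*T<h(i_0)$ for almost all $y$. Then (3) again gives $s\in S$. Both cases contradict $s\notin S$.

Let $m$ be given by Lemma 2. No extension of $(a^*,m)$ forces $T<\delta$ for any $\delta<\kappa$. Hence $(a^*,m)\Vdash T\ge\kappa$. ∎

## 6. Cardinal arithmetic in $W$

**Proposition 10.** *In $W$, κ is inaccessible and GCH holds.*

*Proof.* **Regularity.** Let $\theta<\kappa_{i+1}$, and let $\dot f$ be a term for a function $\theta\to\kappa$. Consider any $(a,m)$ with $i\in\operatorname{dom}s^m$. Let Σ be the set of stems with top object $s^m(i)$, and let $t$ be the part of $s^m$ above level $i$.

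Apply Lemma 9 repeatedly, using the closure of $\mathbb A$. We obtain $a'\le a$ and, for $s\in\Sigma$ and $\alpha<\theta$, pruned conditions $m_{s,\alpha}$ with stem $s\cup t$, such that $(a',m_{s,\alpha})$ forces a bound below κ on $\dot f(\alpha)$.

There are fewer than $\kappa_{i+1}$ pairs $(s,\alpha)$. So we can shrink $m$ to $m^*$ with $m^*(k)\subseteq m_{s,\alpha}(k)$ for all $k>i$ and all $s,\alpha$. Every $n\le m^*$ is compatible with $m_{s,\alpha}$ for $s=s^n\restriction(i+1)$. Thus, for each α, the set $\{m_{s,\alpha}:s\in\Sigma\}$ is predense below $m^*$. It follows that $(a',m^*)$ forces $\dot f$ to be bounded. So κ is regular in $W$.

**GCH below κ.** Repeat this construction for a term $\dot X$ for a subset of an infinite $\theta<\kappa_{i+1}$. This time let $(a',m_{s,\alpha})$ decide "$\alpha\in\dot X$", with truth value $d(s,\alpha)$. By density we may assume that $(a',m^*)$ is in the generic filter.

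For each α, some $m_{s,\alpha}$ belongs to $G$. It is pruned, so for large $F\subseteq i+1$ it has an extension with stem $(x\restriction F)\cup t$. Therefore
$$\alpha\in X\iff d(x\restriction F,\alpha)=1\text{ for large }F\subseteq i+1.$$
By (W2), $W$ thus contains a map from a subset of $(2^{\Sigma\times\theta})^V$ onto $P(\theta)^W$. Here Σ is the set of stems with top object $x_i$. So $|\Sigma|^V\le\lambda_i$, and $|\Sigma|=1$ if $i=0$.

Now let $\theta<\kappa$ be an infinite cardinal of $W$, and let γ be least with $\theta<\kappa_\gamma$. We choose $i$ so that $|\Sigma\times\theta|^W=\theta$.

* If $\gamma=0$, take $i=0$.
* If γ is a successor, take $i=\gamma-1$. Then $\lambda_i<\kappa_i\le\theta$.
* If γ is a limit, take $i=\gamma$. Then $|\lambda_i|^W\le\mu_i\le\theta$ by (W1).

GCH in $V$ now gives $(2^\theta)^W\le(|\Sigma\times\theta|^+)^V$. This ordinal is less than κ and at most $(\theta^+)^W$. So GCH holds below κ, and κ is inaccessible.

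**GCH at κ.** For $p=(t,\alpha)$ with $t\in V$ a set of ordinals, let $X_p$ be the intersection with κ of the α-th element of $L[t,Z]$. Every subset of κ in $W$ has this form.

Suppose $a^*$ reduces the sets $\mathcal T_i=\{\text{“}\beta\in\dot X_p\text{”}:\beta\le i\}$. The *code* of $(p,a^*)$ is the set of triples $(b,s,\beta)$ such that $b$ is a block compatible with $a^*$ and $(a^*\cup b,s)\Vdash^*\beta\in\dot X_p$. There are κ possible triples, so there are $\kappa^+$ possible codes.

If $(p,a^*)$ and $(q,a^*)$ have the same code, then $a^*$ forces $\dot X_p=\dot X_q$. Otherwise some $(a',m)$ with $a'\le a^*$ forces, say, $\beta\in\dot X_p\setminus\dot X_q$. We may assume that $s^m$ has top level $i\ge\beta$ and that $i+1\subseteq\operatorname{dom}a'$. By reduction, $(a'\restriction(i+1),s^m,\beta)$ is in the common code. So $(a',s^m)\Vdash^*\beta\in\dot X_q$, a contradiction.

In $V$, choose one $p$ for each pair of a condition and a code that occurs. By density, the corresponding sets $X_p$ exhaust $P(\kappa)^W$. Hence $2^\kappa=\kappa^+$ in $W$.

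**GCH above κ.** The model $W$ is generic for a complete Boolean algebra of size at most $(\kappa^{++})^V$. Counting names gives $(2^\theta)^W\le(\theta^+)^V$ for all cardinals $\theta\ge\kappa^+$. ∎

## 7. Diamond fails

We first show that the γ-th value of a sequence in $W$ is eventually decided by the levels up to γ.

**Lemma 11 (localization).** *Let $\dot R$ be a term for a κ-sequence, with value $R$. There is a condition $a^*\subseteq A$ such that the following holds for all sufficiently large $\gamma<\kappa$. If $r=R(\gamma)$ belongs to $V_{\kappa_\gamma}$, then*
$$(a^*\cup A\restriction(\gamma+1),\,x\restriction F)\Vdash^*\dot R(\gamma)=r\quad\text{for large }F\subseteq\gamma+1.$$

*Proof.* We argue by density. Let $(a,m)$ be given, where $s_0=s^m$ has top level $i_0$. Take $a^*\le a$ reducing the sets
$$\mathcal T_i=\{\text{“}\dot R(\gamma)=r\text{”}:\gamma\le i,\ r\in V_{\kappa_\gamma}\}.$$
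Let $S$ be the set of stems $t$ for which there are $\gamma\in\operatorname{dom}t$ above $i_0$, $r\in V_{\kappa_\gamma}$, and $a'\le a^*$ with $\gamma+1\subseteq\operatorname{dom}a'$, such that
$$(a',t)\Vdash^*\dot R(\gamma)=r\quad\text{but}\quad(a^*\cup a'\restriction(\gamma+1),\,t\restriction(\gamma+1))\not\Vdash^*\dot R(\gamma)=r.$$

Clearly $s_0\notin S$. We check the hypothesis of Lemma 2, which is trivial for $i<i_0$. Suppose $i>i_0$, $s\notin S$, and $s+y\in S$ for almost all $y$, with witnesses $\gamma_y,r_y,a_y$. We may assume $i+1\subseteq\operatorname{dom}a_y$. By reduction, $\gamma_y\ne i$. So by completeness, $\gamma_y=\gamma\in\operatorname{dom}s$ and $r_y=r$ are constant almost everywhere.

Lemma 8 gives a block $b$ with $(a^*\cup b,s)\Vdash^*\dot R(\gamma)=r$. Since $s\notin S$,
$$(a^*\cup b\restriction(\gamma+1),\,s\restriction(\gamma+1))\Vdash^*\dot R(\gamma)=r.$$
For almost all $y$, the blocks $b$ and $a_y\restriction(i+1)$ have the same trace on $y$. Their restrictions to $\gamma+1$ then have the same trace on $s(\gamma)\prec y$. By Corollary 4 we may replace $b$ by $a_y$ in the last display. This contradicts the choice of $a_y$.

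So some $m^*\le m$ has no extension with stem in $S$. By density, assume that $(a^*,m^*)$ is in the generic filter. Let $\gamma>i_0$ and $r=R(\gamma)\in V_{\kappa_\gamma}$. Choose $(a',n)\le(a^*,m^*)$ in the filter forcing $\dot R(\gamma)=r$, with $n$ pruned, $\gamma\in\operatorname{dom}s^n$ and $\gamma+1\subseteq\operatorname{dom}a'$.

For large $F\subseteq\gamma+1$, put $t=s^n\cup x\restriction F$. Then $t\restriction(\gamma+1)=x\restriction F$. The condition $n+t$ shows that $t\notin S$ and that $(a',t)\Vdash^*\dot R(\gamma)=r$. The conclusion follows. ∎

**Lemma 12 (decoding).** *There is a function $\Delta\in W$ with the following property. Suppose $H\in V$ assigns to each object $y$ a set $H_y\in H(\lambda_y^+)$. Then there is $f:\kappa\to V_\kappa$ in $W$ such that $\Delta(f\restriction\gamma)=H_{x_\gamma}$ for all sufficiently large limit $\gamma<\kappa$.*

*Proof.* By the standard coding of $H(\lambda^+)$, it suffices to treat sets $H_y\subseteq\lambda_y$.

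Let $D\in W$ be a sequence from $V_\kappa$ of limit length $\gamma<\kappa$. By (W1), at most one $r:\lambda_\gamma\to2$ satisfies $D(j)=r\,Z(j,\gamma)$ for all sufficiently large $j<\gamma$. If such an $r$ exists, put
$$\Delta(D)=\{\beta<\lambda_\gamma:r(\ulcorner\gamma,\beta\urcorner)=1\}.$$
In all other cases put $\Delta(D)=\varnothing$.

Given $H$, define $c:\kappa\to2$ in $V$ by
$$c(\ulcorner\gamma,\alpha\urcorner)=1\iff\alpha\in\sigma_y[H_y]\text{ for }U_\gamma\text{-almost all }y.$$
By normality and (1), $U_\gamma$-almost all $y$ satisfy
$$H_y=\{\beta<\lambda_y:c\sigma_y(\ulcorner\gamma,\beta\urcorner)=1\}.$$
By (G2), this holds for $y=x_\gamma$ whenever γ is sufficiently large.

Put $f(j)=c\sigma_j$. Then $f\in W$ by (W3). For $D=f\restriction\gamma$ with γ a limit, the function $r$ above is $c\sigma_\gamma$. ∎

**Proposition 13.** *$\diamondsuit_\kappa$ fails in $W$.*

*Proof.* Let $\langle D_\gamma:\gamma<\kappa\rangle\in W$ with $D_\gamma:\gamma\to V_\kappa$. Put $R(\gamma)=\Delta(D_\gamma)$. Fix a term $\dot R$ for $R$, and take $a^*$ from Lemma 11.

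Work in $V$. For $y$ of level γ, let $\mathcal R_y$ be the set of $r\subseteq\lambda_y$ such that
$$(a^*_{>\gamma}\cup b,s)\Vdash^*\dot R(\gamma)=r$$
for some γ-block $b$ and some stem $s$ with top object $y$. By Corollary 4, $r$ is determined by $s$ and the trace of $b$ on $y$. Hence $|\mathcal R_y|\le\lambda_y$. Choose $H_y\subseteq\lambda_y$ outside $\mathcal R_y$.

Let $f$ be given by Lemma 12. Suppose $f\restriction\gamma=D_\gamma$ for a sufficiently large limit γ. Then $R(\gamma)=H_{x_\gamma}\in V_{\kappa_\gamma}$. Lemma 11 puts this set in $\mathcal R_{x_\gamma}$, a contradiction. So $f$ is guessed at only boundedly many limit ordinals. ∎

## 8. Weak diamond fails

As in [2], the function being coloured will carry a local name for $g(\gamma)$. The colouring has no access to the true block and sequence at which this name should be evaluated. Lemma 3 will show that every candidate gives the same answer.

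**Proposition 14.** *$\Phi_\kappa$ fails in $W$.*

*Proof.* **The colouring.** Work in $W$. Let $\gamma<\kappa$ be a limit ordinal. Consider a sequence of the form
$$\big\langle\,\big(D(j),\langle e_{j,\eta}:\eta<\nu_j\rangle\big):j<\gamma\,\big\rangle$$
for which $\Delta(D)$ has the form $(d,\langle\bar c_{j,\eta}:j<\gamma,\ \eta<\nu_j\rangle)$.

A *candidate* is a pair $(\bar b,\langle\tau_j:j\le\gamma\rangle)\in W$ such that:

* $\bar b\in V$ is a γ-block over $\lambda_\gamma$;
* each $\tau_j:\lambda_j\to\lambda_\gamma$ is an injection in $V$, the ranges increase with $j$, and $\tau_\gamma=\mathrm{id}$;
* the evaluation of $\bar b$ along $\langle(v_j,\tau_j):j\le\gamma\rangle$ is $\langle Z(j,\xi):j\le\xi\le\gamma\rangle$;
* $\bar c_{j,\eta}\tau_j=e_{j,\eta}$ for all $j<\gamma$ and $\eta<\nu_j$.

Choose a candidate if there is one. Let χ give the sequence colour ε if ε is the unique element of $2$ such that
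$$\big(\bar b,\langle(v_j,\tau_j):j\in F\cap\gamma\rangle,\varepsilon\big)\in d\quad\text{for large }F\subseteq\gamma+1.$$
In all other cases the colour is $0$.

We show that for each $g:\kappa\to2$ in $W$ there is $f:\kappa\to V_\kappa$ in $W$ with $\chi(f\restriction\gamma)=g(\gamma)$ on a club. Applied to $1-g$, this refutes $\Phi_\kappa$.

**The function $f$.** Fix a term $\dot g$ for $g$, and take $a^*$ from Lemma 11. In $V$, list the live entries in row $j$ of the long columns of $a^*$ as $\langle(\infty,c_{j,\eta}):\eta<\nu_j\rangle$, where $\nu_j<\kappa$. Let $E\in V$ be a club of limit ordinals that are cuts of $a^*$ and are closed under $j\mapsto\nu_j$.

For $y$ of level $\gamma\in E$, let $d_y$ be the set of triples $(\bar b,\bar s,\varepsilon)$ with the following properties. First, $\bar b$ is a γ-block over $\lambda_y$, and $\bar s$ is a stem of objects over $\lambda_y$ with levels below γ. Second, $\varepsilon<2$ and, writing $b'$ for the lift of $\bar b$ by $y$,
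$$(a^*_{>\gamma}\cup b',\ \sigma_y\bar s+y)\Vdash^*\dot g(\gamma)=\varepsilon.$$
Put
$$H_y=\big(d_y,\langle c_{j,\eta}\sigma_y:j<\gamma,\ \eta<\nu_j\rangle\big)\in H(\lambda_y^+).$$
At levels outside $E$, put $H_y=\varnothing$. Let $f_0$ be given by Lemma 12 for $H$, and define
$$f(j)=\big(f_0(j),\langle c_{j,\eta}\sigma_j:\eta<\nu_j\rangle\big).$$
The second coordinates are values of $Z$ at positions listed in $V$. So $f\in W$.

**Computing the colour.** Let $\gamma\in E$ be sufficiently large, and put $b=A\restriction(\gamma+1)$. There is a candidate for $f\restriction\gamma$: by (T) and (W2), take the trace of $b$ on $x_\gamma$ together with $\tau_j=\sigma_\gamma^{-1}\sigma_j$.

Let $(\bar b,\langle\tau_j\rangle)$ be the candidate that χ chose. Let $b'$ be the lift of $\bar b$ by $x_\gamma$. Put $\sigma'_j=\sigma_\gamma\tau_j$ and $x'_j=(v_j,\sigma'_j)$, so that $x'_\gamma=x_\gamma$.

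By (T), $b'$ along $x'$ and $b$ along $x$ have the same evaluation. The last requirement on candidates gives $c_{j,\eta}\sigma'_j=c_{j,\eta}\sigma_j$ for $j<\gamma$, and for $j=\gamma$ this equation is trivial. Since γ is a cut, this covers all live entries of $a^*_{>\gamma}$ in rows $\le\gamma$. So clauses 1 and 2 of Lemma 3 are true of $x$ and $x'$.

Let $K$ be a common walk for $b$ and $b'$. Apply (2) to both evaluations. For $j\le\gamma$ and $k=\min(K\setminus j)$ we get
$$\sigma'_j=\sigma'_k\,Z(j,k)=\sigma'_k\,\sigma_k^{-1}\sigma_j.$$
Thus $x'$ is the transfer of $x$ from $x\restriction K$ to $x'\restriction K$, and these two stems belong to $V$. Clauses 1 and 2 for this transfer therefore form a true absolute statement about $x\restriction(\gamma+1)$ with parameters in $V$. By (G3), for large $F\subseteq\gamma+1$ it is forced by a condition with stem $x\restriction F$.

Let $F\supseteq K$. On sequences extending $x\restriction F$, the transfer to $x'\restriction F$ coincides with the transfer determined by $K$. So Lemma 3 gives
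$$(a^*_{>\gamma}\cup b,\,x\restriction F)\equiv(a^*_{>\gamma}\cup b',\,x'\restriction F)\quad\text{for large }F\subseteq\gamma+1.$$
Put $\varepsilon=g(\gamma)$. By Lemma 11, the left pair $*$-forces $\dot g(\gamma)=\varepsilon$ for large $F$. So the right pair does too, and it does not $*$-force the opposite value. By the definitions of $d_{x_\gamma}$ and χ, we conclude that $\chi(f\restriction\gamma)=g(\gamma)$. ∎

Propositions 10, 13 and 14 prove the Theorem.
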